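\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{cite}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}

\title{\bf Simpler LP-based Approximations for\\ Facility Location with Hard Capacities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study metric facility location with hard capacities (CFL). Kao proved that the multi-commodity flow relaxation of An, Singh, and Svensson can be rounded within a factor of $(10+\sqrt{67})/2\approx 9.0927$. We give a short, self-contained proof of this theorem, with the better factor $8.5$ against the same relaxation. One averaging argument replaces the sequence of auxiliary LPs and dual solutions in the earlier proof.

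With another choice of its parameter, the same rounding pays at most $2$ times the fractional opening cost plus $20$ times the fractional assignment cost. Standard greedy augmentation then gives an LP-based $3.89$-approximation for CFL. To our knowledge, the best previous ratio by any method was $5+\epsilon$.
\end{abstract}

\section{Introduction}

An instance of facility location with hard capacities (CFL) consists of facilities $\F$ and clients $\D$ in a metric space with distances $c$. Facility $i$ can be opened once, at cost $o_i$, and can then serve up to $u_i$ clients. Every client must be assigned to an open facility, and we minimize the opening costs plus the assignment distances.

The best ratios for CFL have come from local search. Korupolu, Plaxton, and Rajaraman~\cite{KPR} and Chudak and Williamson~\cite{CW} analyzed it for uniform capacities. For general capacities, P\'al, Tardos, and Wexler~\cite{PTW} obtained the first constant, and a series of improvements led to the ratio $5+\epsilon$ of Bansal, Garg, and Gupta~\cite{BGG}.

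LP-based algorithms came later, because the natural relaxation has an unbounded integrality gap. An, Singh, and Svensson~\cite{ASS} answered a question of Williamson and Shmoys~\cite{WS} by introducing the multi-commodity flow network (MFN) relaxation and rounding it within a factor of $288$. Kao~\cite{Kao} lowered the factor to $(10+\sqrt{67})/2\approx 9.0927$. The recent account of Friggstad and Wu~\cite{FW} records no later progress on either line for general CFL, and we know of no proof of Kao's bound other than his own.

More is known when all opening costs are equal. Levi, Shmoys, and Swamy~\cite{LSS} rounded the natural LP within a factor of $5$ in this case, and Kao~\cite{Kao} within a factor of $4$. Local search achieves $3+\epsilon$~\cite{FW}.

\subsection{Our Contribution}

Our main purpose is a simpler proof of Kao's theorem for general CFL~\cite[Theorem~1]{Kao}. We obtain it with a slightly better constant.

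\begin{theorem}\label{thm-main}
CFL has a polynomial-time LP-based $8.5$-approximation algorithm. Its output costs at most $8.5$ times the optimal value of the MFN relaxation.
\end{theorem}

The proof loses little on the opening costs, and a standard technique turns this into a second result. Theorem~\ref{thm-main} does not depend on it.

\begin{theorem}\label{thm-second}
CFL has a polynomial-time LP-based $3.89$-approximation algorithm.
\end{theorem}

The relaxation in Theorem~\ref{thm-second} has an additional family of inequalities. We therefore do not claim that MFN has gap at most $3.89$, nor do we reprove Kao's bound on the natural LP for equal opening costs. Both of our proofs assume only textbook facts about network flows and linear programming, including the ellipsoid method.

\paragraph{Overview of Algorithms and Techniques.}
We follow the round-or-cut plan of An et al.~\cite{ASS}. The facilities with large fractional value are opened, a maximum flow decides which of them to fill, and the relaxation supplies a fractional solution for the remaining clients. From Kao~\cite{Kao} we take the choice of edge capacities in this flow, which leaves room to scale that solution up. We also take his way of treating the small facilities, which builds on Abrams et al.~\cite{AMMP}: an opened facility absorbs fractions of its neighbors, and a client is dropped once little of it remains.

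The hard part is to show that some facility can pay for absorbing its neighbors. Kao solves a new LP in every iteration, bounds distances by its dual solution through complementary slackness, and selects the facility with the least cost per unit of load. We observe that, when the candidates are weighted by their fractional values, facility $i$ absorbs as much load from $k$ as $k$ does from $i$. On average, then, all facilities are consumed at the same rate, and moving their loads costs at most twice the assignment cost consumed. Hence a good candidate exists in \emph{any} fractional solution, optimal or not (Lemma~\ref{lem-move}). Sampling by fractional value is familiar from uncapacitated problems; see Chudak and Shmoys~\cite{CS} and, in an iterative form, Byrka et al.~\cite{BGHLWW}.

A second simplification is to fill the large facilities by a cheapest \emph{integral} assignment and to record only the endpoints of the MFN flow paths. The residual instance then has unit demands, and no flow paths appear in the rounding or its analysis. Three lemmas replace the eleven lemmas and one proposition of~\cite[Section~4]{Kao}.

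\paragraph{Organization of this paper.}
Section~\ref{sec-prelim} sets up the relaxation. Sections~\ref{sec-alg} and~\ref{sec-alg2} describe the two algorithms, and Sections~\ref{sec-proof} and~\ref{sec-proof2} analyze them. The whole proof of Theorem~\ref{thm-main} is in Sections~\ref{sec-prelim}, \ref{sec-alg}, and~\ref{sec-proof}.

\subsection{Preliminaries}\label{sec-prelim}

We assume that the instance is feasible and, after scaling, that all data are nonnegative integers. For a matrix $x$ indexed by facilities and clients, write $x(X,Y):=\sum_{i\in X,\,j\in Y}x_{i,j}$ and $c(x):=\sum_{i,j}c_{i,j}x_{i,j}$. Entries that are not defined are zero. Write $o(y):=\sum_i o_iy_i$, $o(S):=\sum_{i\in S}o_i$, and $\psi(x,y):=o(y)+c(x)$.

A \emph{point} is a pair $(x,y)\in[0,1]^{\F\times\D}\times[0,1]^{\F}$. A \emph{solution} is an integral point with $x(\F,j)=1$ for all $j$ and $x(i,\D)\le u_iy_i$ for all $i$. Let $C(S)$ be the least cost of assigning all clients to $S\subseteq\F$ within the capacities. This is a min-cost flow problem, so allowing fractional assignments, or assigning more than one unit of a client, does not lower its value.

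\paragraph{The MFN relaxation.}
A partial assignment is a matrix $g\ge0$ with $g(i,\D)\le u_i$ and $d_j:=1-g(\F,j)\ge0$ for all $i,j$. Let $N(x,g)$ be the network with arcs $j\to i$ of capacity $x_{i,j}$ and arcs $i\to j$ of capacity $g_{i,j}$. A point belongs to the MFN relaxation~\cite{ASS} if the following holds for every $g$. All clients $j$ can simultaneously send $d_j$ units along paths of $N(x,g)$ to facilities, so that each facility $i$ absorbs at most $d_jy_i$ from each $j$ and at most $(u_i-g(i,\D))\,y_i$ in total.

We need only the following consequence of these constraints.

\begin{definition}[Tests]
A \emph{test} consists of sets $T\subseteq\F$ and $A\subseteq\D$ and a matrix $g\in\{0,1\}^{T\times A}$ with $g(i,A)=u_i$ for $i\in T$ and $g(T,j)\le1$ for $j\in A$. Let $B:=\{j\in A: g(T,j)=0\}$. A point $(x,y)$ \emph{passes} the test if there is a matrix $z\ge0$ on $(\F\setminus T)\times B$ such that, for all $i\notin T$ and $j\in B$,
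\begin{subequations}\label{eq-test}
\begin{align}
& z(\F,j)=1, \label{t-cover}\\
& z_{i,j}\le y_i \quad\text{and}\quad z(i,B)\le u_iy_i, \label{t-natural}\\
& z(i,B)\le x(i,A), \label{t-load}\\
& c(z)\le c(x)+c(g). \label{t-cost}
\end{align}
\end{subequations}
Let $\PP$ be the set of points that pass all tests.
\end{definition}

Once $g$ has filled $T$, the clients in $B$ must be served elsewhere. The first two lines are the natural LP for this residual instance, and the last two tie it to $x$.

A \emph{cut} for a point is a linear inequality that fails at the point, holds on $\PP$, and has encoding length polynomial in the size of the instance. The next lemma adapts the validity and separation results of~\cite{ASS}. A similar flow decomposition appears in~\cite[Lemma~1]{ZX}.

\begin{lemma}\label{lem-relax}
$\PP$ is a polytope that contains all solutions and all points of the MFN relaxation. Given a test and a rational point, we can find in polynomial time either a matrix $z$ satisfying~\eqref{eq-test} or a cut.
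\end{lemma}

\begin{proof}
Fix a test. Suppose that a path flow in $N(x,g)$ sends one unit from each $j\in B$ to $\F\setminus T$, and let $z_{i,j}$ be the amount sent from $j$ to $i$. Then~\eqref{t-cover} holds. The paths visit no client outside $A$, so the capacities of their last arcs give~\eqref{t-load}. The triangle inequality gives~\eqref{t-cost}.

For an MFN point, such a flow exists and satisfies~\eqref{t-natural} by definition. For a solution, saturate all arcs incident to $A$. The net outflow is $1$ on $B$, is $0$ on $A\setminus B$, and is $u_i-x(i,A)\ge0$ at each $i\in T$. In a path decomposition, the paths starting in $B$ therefore form such a flow. Here~\eqref{t-natural} follows from $z(i,B)\le x(i,A)\le u_iy_i$, $z_{i,j}\le1$, and $y_i\in\{0,1\}$.

Finally, write~\eqref{eq-test} and $z\ge0$ as $Qz\le q(x,y)$ with $q$ affine. The coefficients of $Q$ and $q$ are integers of polynomial length. If the system is infeasible, then by Farkas' lemma some vertex $v$ of $\{v\ge0: v^\top Q=0,\ \mathbf 1^\top v=1\}$ has $v^\top q(x,y)<0$. Linear programming finds it, and $v^\top q\ge0$ is a cut. Within the unit cube, these finitely many inequalities define $\PP$.
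\end{proof}

\section{LP-based Approximation for CFL}\label{sec-alg}

We derive Theorem~\ref{thm-main} from the following statement.

\begin{theorem}\label{thm-round}
Given a rational point $(x,y)$ and a rational $\alpha\in(0,1/2]$, we can find in polynomial time either a cut or a set $F^*\subseteq\F$ with
\[
o(F^*)+C(F^*)\;\le\;\frac1\alpha\cdot o(y)+\frac{7-4\alpha}{(1-\alpha)^2}\cdot c(x).
\]
\end{theorem}

The corresponding bound in~\cite{Kao} has $3/(2\alpha)$ in place of $1/\alpha$ and requires $\alpha\le1/3$.

\paragraph{The Outer Framework.}
Take $\alpha=1/8$, so that both coefficients are at most $\rho:=416/49<8.49$. Let $\lambda^*$ be the minimum of $\psi$ over $\PP$. By Lemma~\ref{lem-relax}, it is at most the integral optimum and at most the MFN optimum. By Theorem~\ref{thm-round}, the integral optimum is at most $\rho\lambda^*$. As the costs are integers, either $\lambda^*=0$ or $\lambda^*>0.1$.

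The ellipsoid method finds a point of a polytope, or declares it empty, in polynomial time, given a separation oracle and a polynomial bound on the encoding length of the defining inequalities~\cite[Theorem~6.4.1]{GLS}. For a guess $\lambda$, run it on $\PP\cap\{\psi\le\lambda\}$. A query outside the unit cube or with $\psi>\lambda$ is separated directly. Any other query goes to Theorem~\ref{thm-round}, and we stop as soon as a set $F^*$ is returned. We thus obtain a solution of cost at most $\rho\lambda$ or learn that $\lambda<\lambda^*$.

Try $\lambda=0$ and then $\lambda=0.1\cdot1.0001^k$ for $k=0,1,2,\dots$. The first success comes after polynomially many guesses and has $\lambda\le1.0001\lambda^*$. Its cost is at most $8.5\lambda^*$, which proves Theorem~\ref{thm-main}. It remains to give the algorithm for Theorem~\ref{thm-round}.

\paragraph{Initial Classification.}
Let $U:=\{i:y_i\ge\alpha\}$ be the large facilities and $I:=\{i:0<y_i<\alpha\}$ the small ones. Put
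\[
\eps:=\frac{\alpha}{1-\alpha}\le1 \qquad\text{and}\qquad \gamma:=1+\eps=\frac1{1-\alpha}.
\]

\paragraph{Choosing the Test.}
Compute a matrix $h$ on $U\times\D$ that maximizes $h(U,\D)$ subject to
\[
0\le h_{i,j}\le\gamma x_{i,j},\qquad h(U,j)\le1,\qquad h(i,\D)\le u_i .
\]
Its residual graph has an arc $j\to i$ when $h_{i,j}<\gamma x_{i,j}$ and an arc $i\to j$ when $h_{i,j}>0$. Let $A\subseteq\D$ and $T\subseteq U$ be the nodes reachable from the clients with $h(U,j)<1$, these clients included. Let $g$ be a cheapest matrix for which $(T,A,g)$ is a test. Apply Lemma~\ref{lem-relax} to this test. If it gives a cut, return the cut. Otherwise we have a matrix $z$ satisfying~\eqref{eq-test}.

\paragraph{Iterative Rounding for the Small Facilities.}
The matrix $\gamma z$ serves $1+\eps$ units of each client in $B$, so each can afford to lose $\eps$. For $k\in I$ and $j\in B$, set $p_k:=y_k/\alpha$ and $w_{k,j}:=\eps z_{k,j}/y_k$. Then $p_kw_{k,j}=\gamma z_{k,j}$, and by~\eqref{t-natural} and the definition of $I$,
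\begin{equation}\label{eq-w}
p_k\le1,\qquad w_{k,j}\le\eps,\qquad w(k,B)\le u_k .
\end{equation}
The matrix $w$ stays fixed, while the weights $p$ decrease. The current weights determine the remaining amount $r_j$ of each client, the set $D'$ of \emph{active} clients, and the load $\ell_k$ and budget $b_k$ of one unit of facility $k$:
\[
r_j:=\sum_{k\in I}p_kw_{k,j},\qquad D':=\{j\in B:r_j>\eps\},
\]
\[
\ell_k:=w(k,D'),\qquad b_k:=o_k+2\sum_{j\in D'}c_{k,j}w_{k,j}.
\]
A \emph{move} is a facility $i\in I$ together with a vector $t\in\mathbb R^I$ such that
\begin{subequations}\label{eq-move}
\begin{align}
& 0\le t\le p \quad\text{and}\quad t_i=p_i>0, \label{m-box}\\
& \textstyle\sum_k\ell_kt_k\le u_i, \label{m-load}\\
& \textstyle o_i+\sum_k c_{i,k}\ell_kt_k\le\sum_k b_kt_k. \label{m-pay}
\end{align}
\end{subequations}
In words, $i$ absorbs $t_k$ units of each facility $k$, including all of itself. The absorbed load fits in $i$, and the absorbed budget pays for opening $i$ and moving that load to it.

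While $D'\neq\emptyset$, find a move $(i,t)$, open $i$, set $\bar x_{i,j}:=\sum_k t_kw_{k,j}$ for $j\in D'$, and replace $p$ by $p-t$.

\paragraph{Final Output.}
Let $I^*$ be the set of facilities opened by the moves. Return $F^*:=U\cup I^*$ with a min-cost assignment. Section~\ref{sec-proof} contains the analysis.

\section{$3.89$-Approximation for CFL}\label{sec-alg2}

For $\alpha=1/2$, the coefficients in Theorem~\ref{thm-round} are $2$ and $20$. We balance them by cost scaling and greedy augmentation, as was done for uncapacitated facility location by Guha and Khuller~\cite{GK}, Charikar and Guha~\cite{CG}, and Mahdian, Ye, and Zhang~\cite{MYZ}. The only new ingredient is the starting solution.

For $S\subseteq\F$ with $C(S)<\infty$, let $\Delta_i(S):=C(S)-C(S\cup\{i\})\ge0$. Let $\PP^+$ be the set of points of $\PP$ that satisfy, for every such $S$,
\begin{equation}\label{eq-aug}
c(x)+\sum_{i\in\F}\Delta_i(S)\,y_i\;\ge\;C(S).
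\end{equation}
These are submodular inequalities of the kind used by Nemhauser and Wolsey~\cite{NW}.

\paragraph{The Rounding Process.}
Let $\delta:=6.6$. Given a point $(x,y)$, apply Theorem~\ref{thm-round} with $\alpha=1/2$ and opening costs $\delta o_i$. This is allowed because $\PP$ does not depend on the opening costs and the proof of the theorem does not need them to be integers. If the result is a cut, return it. Otherwise we have a set $S_0$ with
\begin{equation}\label{eq-start}
o(S_0)+\frac{C(S_0)}{\delta}\;\le\;2\,o(y)+\frac{20}{\delta}\,c(x).
\end{equation}
Start from $S:=S_0$ and repeat the following step while $C(S)>\psi(x,y)$. If~\eqref{eq-aug} fails for $S$, return it as a cut for $\PP^+$. Otherwise add to $S$ a facility that minimizes $o_i/\Delta_i(S)$ among those with $\Delta_i(S)>0$.

\paragraph{Final Output.}
When the loop ends, return $S$ with a min-cost assignment. We prove the following in Section~\ref{sec-proof2}.

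\begin{theorem}\label{thm-round2}
$\PP^+$ contains all solutions. In polynomial time, the process above returns either a cut for $\PP^+$ or a set $S$ with $o(S)+C(S)\le3.888\,\psi(x,y)$.
\end{theorem}

The outer framework, run on $\PP^+$ with $\rho=3.888$, now gives Theorem~\ref{thm-second}.

\section{Proof of Theorem~\ref{thm-round}}\label{sec-proof}

We first show that every step can be carried out. We then bound the cost of the moves and assemble a fractional assignment to $F^*$.

\subsection{The feasibility of the algorithm}

Let $h'$ be the restriction of $h$ to $(U\setminus T)\times(\D\setminus A)$.

\begin{lemma}\label{lem-flow}
The matrix $g$ exists, and
\begin{enumerate}
\item[(i)] $c(g)+c(h')\le\gamma\,c(x)$;
\item[(ii)] $h'(U,j)=1$ for every $j\notin A$;
\item[(iii)] $h'(i,\D)+\gamma\,x(i,A)\le u_i$ for every $i\in U\setminus T$.
\end{enumerate}
\end{lemma}

\begin{proof}
No residual arc leaves $A\cup T$. Hence $h=0$ on $T\times(\D\setminus A)$ and $h=\gamma x$ on $(U\setminus T)\times A$. The first fact gives~(ii), since $h$ fully assigns the clients outside $A$. The second shows that the left side of~(iii) equals $h(i,\D)$.

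Since $h$ has no augmenting path, every $i\in T$ has $h(i,A)=h(i,\D)=u_i$. So the restriction of $h$ to $T\times A$ is a fractional solution of the transportation problem that defines $g$. By integrality, $g$ exists, can be found by a min-cost flow, and costs no more than this restriction. Thus $c(g)+c(h')\le c(h)\le\gamma\,c(x)$.
\end{proof}

The next lemma is the main step.

\begin{lemma}\label{lem-move}
If $D'\ne\emptyset$, then a move exists.
\end{lemma}

\begin{proof}
Let $i$ and $k$ range over $K:=\{k\in I:p_k\ell_k>0\}$, and let all vectors $t$ vanish outside $K$. Facilities outside $K$ contribute nothing to $r_j$ for active $j$. In particular, $K\neq\emptyset$. Define
\[
M_{i,k}:=\sum_{j\in D'}\frac{w_{i,j}\,w_{k,j}}{r_j}
\qquad\text{and}\qquad
t^{(i)}_k:=\frac{p_kM_{i,k}}{\ell_k}.
\]
The matrix $M$ is symmetric, and $\sum_kp_kM_{i,k}=\ell_i$ by the definition of $r_j$. Also $M_{i,k}\le\ell_k$, because $w_{i,j}\le\eps<r_j$. Therefore
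\begin{equation}\label{eq-three}
0\le t^{(i)}\le p,\qquad \sum_k\ell_kt^{(i)}_k=\ell_i\le u_i,\qquad \sum_ip_it^{(i)}_k=p_k .
\end{equation}
Now sum the left side of~\eqref{m-pay} over the candidates $(i,t^{(i)})$ with weights $p_i$. Using $c_{i,k}\le c_{i,j}+c_{k,j}$, then the definition of $r_j$, and then the last identity in~\eqref{eq-three}, we get
\begin{align*}
\sum_ip_i\Big(o_i+\sum_kc_{i,k}\ell_kt^{(i)}_k\Big)
&\le\sum_ip_io_i+\sum_{j\in D'}\frac1{r_j}\sum_{i,k}(c_{i,j}+c_{k,j})\,p_iw_{i,j}\,p_kw_{k,j}\\
&=\sum_kp_ko_k+2\sum_{j\in D'}\sum_kc_{k,j}\,p_kw_{k,j}\\
&=\sum_kp_kb_k\;=\;\sum_ip_i\sum_kb_kt^{(i)}_k .
\end{align*}
So for some $i\in K$, the vector $t^{(i)}$ satisfies~\eqref{m-pay} as well as~\eqref{m-load}.

It remains to arrange $t_i=p_i$. The unit vector $e_i$ also satisfies~\eqref{m-load} and~\eqref{m-pay}, since $\ell_i\le u_i$, $c_{i,i}=0$, and $o_i\le b_i$. As $t^{(i)}_i\le p_i\le1$, some convex combination $t$ of $t^{(i)}$ and $e_i$ has $t_i=p_i$. Its other coordinates lie between $0$ and those of $t^{(i)}$. Hence $(i,t)$ is a move.
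\end{proof}

\paragraph{Running time.}
A move sets $p_i$ to zero, so no facility is opened twice and there are at most $|I|$ moves. To find one, maximize $\sum_k(b_k-c_{i,k}\ell_k)\,t_k$ subject to~\eqref{m-box} and~\eqref{m-load}, for each $i$ with $p_i>0$. By Lemma~\ref{lem-move}, the maximum is at least $o_i$ for some $i$.

This is a fractional knapsack problem. Its greedy solution has $t_k\in\{0,p_k\}$ for all but at most one $k$, whose value is fixed by equality in~\eqref{m-load}. If $L$ is a common denominator of $w$, a move thus multiplies a common denominator of $p$ by at most the integer $L\ell_k\le L|B|$. All numbers therefore keep polynomial length.

\subsection{The rounded assignment $\bar x$ to $I^*$}

Let $z_I$ and $z_U$ be the restrictions of $z$ to the facilities in $I$ and in $U$. By~\eqref{t-natural}, $z=z_I+z_U$.

\begin{lemma}\label{lem-small}
We have $\bar x(i,B)\le u_i$ for $i\in I^*$ and $\bar x(I^*,j)\ge\gamma z(I,j)-\eps$ for $j\in B$. Moreover,
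\[
o(I^*)+c(\bar x)\;\le\;\frac1\alpha\sum_{k\in I}o_ky_k+3\gamma\,c(z_I).
\]
\end{lemma}

\begin{proof}
The first claim is~\eqref{m-load}. For the second, $r_j$ starts at $\gamma z(I,j)$, and as long as $r_j>\eps$, each move assigns to $j$ exactly the amount by which $r_j$ drops.

By $c_{i,j}\le c_{i,k}+c_{k,j}$ and~\eqref{m-pay}, a move $(i,t)$ costs
\[
o_i+\sum_{j\in D'}c_{i,j}\bar x_{i,j}
\;\le\; o_i+\sum_kt_k\Big(c_{i,k}\ell_k+\sum_{j\in D'}c_{k,j}w_{k,j}\Big)
\;\le\;\sum_kt_k\Big(o_k+3\sum_{j\in B}c_{k,j}w_{k,j}\Big).
\]
Over all moves, the values $t_k$ sum to at most $y_k/\alpha$. Since $(y_k/\alpha)\,w_{k,j}=\gamma z_{k,j}$, the bound follows.
\end{proof}

\subsection{The overall guarantee}

Consider the fractional assignment
\[
\hat x:=g+h'+\gamma z_U+\bar x ,
\]
which uses only facilities in $F^*$.

Every client is served. Those outside $A$ are served by $h'$, by Lemma~\ref{lem-flow}(ii), and those in $A\setminus B$ by $g$. By Lemma~\ref{lem-small} and~\eqref{t-cover}, a client in $B$ receives at least $\gamma-\eps=1$.

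Every capacity is respected. A facility in $T$ is used only by $g$, and one in $I^*$ only by $\bar x$. A facility $i\in U\setminus T$ has load $h'(i,\D)+\gamma z(i,B)\le u_i$, by~\eqref{t-load} and Lemma~\ref{lem-flow}(iii).

Hence $C(F^*)\le c(\hat x)$. We have $o(U)\le\frac1\alpha\sum_{i\in U}o_iy_i$, and $c(z)\le(1+\gamma)\,c(x)$ by~\eqref{t-cost} and Lemma~\ref{lem-flow}(i). With Lemmas~\ref{lem-flow} and~\ref{lem-small}, this gives
\[
o(F^*)+C(F^*)\;\le\;\frac{o(y)}\alpha+c(g)+c(h')+3\gamma\,c(z)
\;\le\;\frac{o(y)}\alpha+(4\gamma+3\gamma^2)\,c(x).
\]
Since $4\gamma+3\gamma^2=(7-4\alpha)/(1-\alpha)^2$, Theorem~\ref{thm-round} follows. \qed

\section{Proof of Theorem~\ref{thm-round2}}\label{sec-proof2}

\subsection{The validity of the added inequalities}

The following fact is known from the analysis of local search~\cite{KPR,CW,PTW}. We include its proof.

\begin{lemma}\label{lem-valid}
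Every solution $(x,y)$ satisfies~\eqref{eq-aug}.
\end{lemma}

\begin{proof}
Let $\sigma$ be an optimal assignment to $S$. View $x-\sigma$ as a flow, with positive entries directed from clients to facilities and negative entries the other way. Flow is conserved at the clients. So it decomposes into cycles and paths, where each path runs from a facility with less load in $x$ than in $\sigma$ to one with more. In particular, each path starts in $S$ and ends at some $i$ with $y_i=1$.

Adding any subfamily of these pieces to $\sigma$ gives an assignment of all clients. Loads change only at the ends of the chosen paths and stay between their values in $\sigma$ and in $x$, so the capacities hold. For $i\notin S$, adding the paths that end at $i$ gives an assignment to $S\cup\{i\}$. These paths therefore save at most $\Delta_i(S)\,y_i$. Adding instead the cycles and the paths that end in $S$ gives an assignment to $S$, so these save nothing. The savings of all pieces sum to $C(S)-c(x)$, which proves~\eqref{eq-aug}.
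\end{proof}

\subsection{Approximation Guarantee}

Write $\Phi:=o(y)$ and $E(S):=C(S)-c(x)$, so that the loop runs while $E(S)>\Phi$. Consider an iteration that returns no cut. Then $\sum_k\Delta_k(S)\,y_k\ge E(S)>0$, so some facility has $\Delta_k(S)>0$, and the chosen facility $i$ satisfies
\begin{equation}\label{eq-ratio}
\Phi\;\ge\;\frac{o_i}{\Delta_i(S)}\sum_k\Delta_k(S)\,y_k\;\ge\;\frac{o_i}{\Delta_i(S)}\,E(S).
\end{equation}
As $i\notin S$, the loop adds at most $|\F|$ facilities and takes polynomial time.

Define $\phi(s):=s$ for $s\le\Phi$ and $\phi(s):=\Phi+\Phi\ln(s/\Phi)$ for $s>\Phi$, reading the latter as $0$ if $\Phi=0$. This function is concave and has slope $\Phi/s$ at $s>\Phi$. Adding $i$ therefore lowers $\phi(E(S))$ by at least $\Delta_i(S)\,\Phi/E(S)$, which is at least $o_i$ by~\eqref{eq-ratio}. So $o(S)+\phi(E(S))$ never increases.

At the end of the loop, $\phi(E(S))=E(S)$. The supporting line of slope $1/\delta$ at $s=\delta\Phi$ gives $\phi(s)\le\Phi\ln\delta+s/\delta$ for all $s$. Together with~\eqref{eq-start}, we obtain
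\begin{align*}
o(S)+C(S)&\le c(x)+o(S_0)+\phi(E(S_0))\\
&\le c(x)+o(S_0)+\Phi\ln\delta+\frac{C(S_0)-c(x)}{\delta}\\
&\le(2+\ln\delta)\,o(y)+\Big(1+\frac{19}\delta\Big)\,c(x).
\end{align*}
For $\delta=6.6$, both coefficients are below $3.888$. With Lemmas~\ref{lem-relax} and~\ref{lem-valid}, this proves Theorem~\ref{thm-round2}. \qed

\end{document}
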